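# The pointed sphere conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Carnot group admits a quasi-Möbius map moving the point at infinity only if it is the Iwasawa group of a rank one symmetric space. Together with a theorem of Carrasco Piaggio, this proves Cornulier's pointed sphere conjecture for all Heintze groups. It also removes the hypothesis of 1-quasiconformality from Freeman's classification of invertible Carnot groups.

## 1. Introduction

Let $G$ be a Carnot group with a Carnot–Carathéodory distance $d$, and let $\hat G=G\cup\{\infty\}$ be its sphericalization. A *metric inversion* is a homeomorphism $\phi$ of $G\setminus\{p\}$ such that $d(\phi x,\phi y)$ is comparable to $d(x,y)/(d(x,p)d(y,p))$. We call $G$ an *Iwasawa group* if it is $\mathbb R^n$, a Heisenberg group, a quaternionic Heisenberg group, or the octonionic Heisenberg group.

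Freeman [F] proved that only Iwasawa groups admit 1-quasiconformal metric inversions. Freeman and Le Donne [FL] record the case of arbitrary metric inversions as open. We prove more.

**Theorem 1.** *For a Carnot group $G$ the following are equivalent.*

1. *$G$ is an Iwasawa group.*
2. *$G$ admits a metric inversion.*
3. *Some quasi-Möbius homeomorphism of $\hat G$ moves $\infty$.*

A *purely real Heintze group* is a group $N\rtimes\mathbb R$, where $N$ is simply connected and nilpotent and $\mathbb R$ acts through a derivation with positive eigenvalues. Every negatively curved homogeneous manifold is quasi-isometric to such a group. Its boundary is $N\cup\{\infty\}$. The next statement is Cornulier's pointed sphere conjecture [Co, Conjecture 19.104].

**Theorem 2.** *Let $H$ be a purely real Heintze group that is not a rank one symmetric space for any left-invariant metric. Then every self-quasi-isometry of $H$ fixes $\infty$.*

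**Previous results.** Carrasco Piaggio [CP], extending work of Pansu [P2] and Xie [X1], proved Theorem 2 when $H$ is not of Carnot type. For Carnot type, let $\Gamma$ be the group of graded automorphisms of $G=N$. Three situations were understood.

- If $\Gamma$ is reducible on the first layer, there is an invariant foliation; see [LPX, §5].
- If $\Gamma$ acts by similarities, quasiconformal maps are conformal, and these are classified [P1, CC, CO].
- If $G$ is non-rigid and not Iwasawa, quasiconformal maps preserve a foliation up to an automorphism, or are (anti)holomorphic [X2, KMX1, KMX2].

These methods miss the main case, in which $\Gamma$ is irreducible and noncompact modulo dilations. Free nilpotent groups are examples. For rigid groups, smoothness of quasiconformal maps is the open Regularity Conjecture of [KMX1]. We neither prove nor use it.

**Method.** We start from the theorem of Kleiner, Müller and Xie that pullbacks of closed forms satisfy linear equations governed by Rumin's weight filtration [R]. We look for a $\Gamma$-invariant space of forms on which these equations have no compactly supported solutions. If that space also carries a solution vanishing on an open set, an inversion turns it into a compactly supported solution, which is a contradiction. We construct such spaces from faces of the weight polytope of the first layer. A Hartogs-type argument and a degree argument cover the remaining cases.

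## 2. Linear equations for pullbacks

Let $\mathfrak g=\bigoplus_{j\ge1}\mathfrak g_j$ be the Lie algebra of $G$, with $\dim\mathfrak g\geq2$, and let $Q=\sum j\dim\mathfrak g_j$. Covectors in $\mathfrak g_j^*$ have weight $j$. Let $\Lambda^{k,w}$ be the space of complex left-invariant $k$-forms of weight $w$. A form $\Omega$ has *weight $\ge w$* if its components of lower weight vanish. Its *leading part* $\Omega_w$ is then its component of weight $w$.

From now on, an *inversion* is any quasi-Möbius homeomorphism $f$ of $\hat G$ that moves $\infty$. We write $p=f^{-1}(\infty)$ and $q=f(\infty)$.

We use the following standard facts [P1, HK, KMX1]. On $G\setminus\{p\}$ the map $f$ is quasiconformal and lies in $W^{1,r}_{\rm loc}$ for some $r>Q$. Its Pansu differential $Df(x)\in\Gamma$ exists almost everywhere. The Jacobian $\det Df$ has constant sign, and $\|Df|_{\mathfrak g_1}\|^Q\le C|\det Df|$. Both $f$ and $f^{-1}$ preserve null sets, and the change of variables formula holds.

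Put $f_P^*\Omega(x)=Df(x)^*\Omega(f(x))$. Quasi-Möbius homeomorphisms of $\hat G$ are bi-Hölder. Hence there is $N$ such that, for $\omega\in\Lambda^{k,w}$ with $k\geq1$,
$$\int_{d(x,p)>r}|f_P^*\omega|^{Q/w}=O(r^{-N})\qquad(r\to0).\tag{2.1}$$

**Approximation theorem** [KMX1]. *There are smooth maps $f_\rho$, defined on open sets exhausting $G\setminus\{p\}$ and converging locally uniformly to $f$, with the following property. If $\Omega,\eta$ are smooth forms of complementary degrees and of weights $\ge w$ and $\ge Q-w$, and $\eta$ has compact support in $G\setminus\{p\}$, then*
$$\int f_\rho^*\Omega\wedge\eta\longrightarrow\int f_P^*\Omega\wedge\eta .$$

Let $U$ be the algebra of complex left-invariant differential operators, and let $\mathcal D$ be its skew field of fractions. Write $P\mapsto P^t$ for the anti-automorphism with $X^t=-X$ for $X\in\mathfrak g$. Forms with coefficients in a left $U$-module carry the Chevalley–Eilenberg differential $d$. With coefficients in $C^\infty(G)$ this is the de Rham complex. With coefficients in $\mathcal D$ the complex is exact, because a nonzero central element of $\mathfrak g$ acts both invertibly and null-homotopically.

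An *equation* in bidegree $(k,w)$ is an operator $D\in U\otimes(\Lambda^{k,w})^*$ for which there is a left-invariant operator $B$ such that
$$D\Omega_w=B\,d\Omega\quad\text{for all $k$-forms $\Omega$ of weight }\ge w.$$
The equations form a graded left $U$-module, invariant under graded automorphisms. A *solution* is a $\Lambda^{k,w}$-valued object annihilated by all equations.

**Lemma 2.1.**

(a) *A solution with polynomial coefficients, or with coefficients in $\mathcal D$, is the leading part of a closed form with coefficients of the same kind.*

(b) *If $\Omega$ is smooth, closed and of weight $\ge w$, then $f_P^*\Omega_w$ is a distributional solution on $G\setminus\{p\}$.*

(c) *Let $X_i$ be a basis of $\mathfrak g_1$, with dual basis $\xi^i$. Each Lie algebra cycle $\tau\in\Lambda^{k+1}\mathfrak g$ of weight $w+1$ gives an equation $\sigma_\tau=\sum_iX_i\otimes\iota_{\xi^i}\tau$.*

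*Proof.* (a) Write $\Omega=u+v$, with $u$ of weight $w$ and $v$ of higher weight, so that $d\Omega=D_0u+D_1v$. The equations are the operators $BD_0$ with $BD_1=0$. These are the compatibility conditions for solving $D_1v=-D_0u$. They suffice for coefficients in an injective module. The module $\mathcal D$ is injective. The polynomials form the graded dual of $U$, which is injective among graded modules.

(b) For a test function $\varphi$, put $\eta=B^t\varphi$. Then $\int\Omega'\wedge d\eta=\pm\int\varphi\,D\Omega'_w$ for every $\Omega'$ of weight $\ge w$. In particular $d\eta$ has weight $\ge Q-w$. Now pass to the limit in $\int f_\rho^*\Omega\wedge d\eta=0$.

(c) If $\Omega$ has weight $\ge w$, then $d\Omega(\tau)=\sigma_\tau\Omega_w$. ∎

**Definition.** A nonzero space $M\subset\Lambda^{k,w}$ of closed forms, with $k\ge1$, is *stiff* if $0$ is the only solution in $\mathcal D\otimes M$.

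If $M$ is stiff, linear algebra over $\mathcal D$ gives, for each $\lambda\in M^*$, a nonzero homogeneous $P\in U$ such that $P\otimes\lambda$ is the restriction of an equation to $M$.

## 3. Three obstructions to inversions

For a real $\xi\in\mathfrak g_1^*$, let $\ell_\xi:G\to\mathbb R$ be the homomorphism with differential $\xi$.

**Proposition 3.1.** *Let $M$ be a $\Gamma$-invariant stiff space. Suppose there are a real $\xi\ne0$ and $0\ne m\in M$ such that $\ell_\xi^{\,j}m$ is a solution for every $j\geq0$. Then $G$ has no inversion. The hypothesis holds in particular if $\xi\wedge m=0$.*

*Proof.* Let $f$ be an inversion, with $p$ the identity element. Choose a nonzero continuous function $g$ on $\mathbb R$ that vanishes near $\ell_\xi(q)$. By Lemma 2.1 and polynomial approximation,
$$v=g(\ell_\xi\circ f)\,f_P^*m$$
is an $M$-valued solution on $G\setminus\{p\}$. It has bounded support, and it is nonzero because $Df$ is invertible.

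Let $v_0$ be a nonzero component of $v$. Then $Pv_0=0$ off $p$, for some nonzero $P\in U$ homogeneous of degree $a$. Let $h$ be a homogeneous polynomial of degree $j+a$. Test the equation against $h$ times a cutoff that vanishes on $B(p,r)$ and equals $1$ outside $B(p,2r)$. By (2.1), the error from the cutoff is $O(r^{j-N})$. Hence $\int v_0P^th=0$ whenever $j>N$.

The operator $P^t$ maps homogeneous polynomials of degree $j+a$ onto those of degree $j$, because it is dual to a multiplication in the domain $U$. So $v_0$ is orthogonal to all homogeneous polynomials of degree $>N$. Multiplying $v_0$ by one such nonzero polynomial gives a compactly supported integrable function orthogonal to all polynomials. Thus $v_0=0$, a contradiction. ∎

**Corollary 3.2.** *If $\Gamma$ is reducible on $\mathfrak g_1$, then $G$ has no inversion.*

*Proof.* Let $W\subset\mathfrak g_1$ be a proper nonzero invariant subspace, and let $M\subset\Lambda^{1,1}$ be its annihilator. A closed 1-form over $\mathcal D$ is $dg$ for some $g\in\mathcal D$. If its leading part lies in $\mathcal D\otimes M$, then $Wg=0$, so $g=0$. Thus $M$ is stiff. Apply Proposition 3.1 with $m=\xi\in M$ real. ∎

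**Proposition 3.3.** *Suppose $\mathfrak g$ has a nonzero diagonalizable graded derivation $E$, with nonnegative eigenvalues, whose kernel $\mathfrak a$ is nonzero and abelian. If there is a $\Gamma$-invariant stiff space $M$, then $G$ has no inversion.*

*Proof.* The map $\pi=\lim_{t\to\infty}e^{-tE}$ is a graded retraction onto $\mathfrak a$. Hence $\mathfrak a\subset\mathfrak g_1$. The eigenvalues of $E$ on $U$ are nonnegative, its kernel there is $U(\mathfrak a)$, and $\pi$ kills the other eigenspaces.

Let $M_0^*$ be the lowest eigenspace of $E$ in $M^*$, and let $M_0\subset M$ be the dual eigenspace. The equations restricted to $M$ are graded by $E$. Their part in $U(\mathfrak a)\otimes M_0^*$ is a homogeneous constant coefficient system $\mathcal E_0$ on $A=\exp\mathfrak a$. For $\psi:A\to M_0$, the function $\psi\circ\pi$ satisfies all equations of higher $E$-degree automatically.

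If the symbol of $\mathcal E_0$ kills some $m\ne0$ at a real covector $\xi\ne0$, then Proposition 3.1 applies to $\xi\circ\pi$ and $m$.

Otherwise the Fourier transform shows that $\mathcal E_0$ has no nonzero solution in $L^{Q/w}(A)$. Let $f$ be an inversion and $\omega\in M$. By (2.1) and Fubini's theorem, the $M_0$-component of $f_P^*\omega$ is an $L^{Q/w}$ solution of $\mathcal E_0$ on almost every coset $xA$. So it vanishes almost everywhere, for every $\omega\in M$. This contradicts $Df(x)^*M=M$. ∎

**Proposition 3.4.** *Let $\mathfrak g=\mathfrak a\oplus\mathfrak n$, with $\mathfrak a,\mathfrak n$ nonzero graded subalgebras. For $\gamma\in\Gamma$ put $J(\gamma)=\det(\mathrm{pr}_{\mathfrak a}\gamma|_{\mathfrak a})$. Suppose that, for every inversion $f$ and almost every coset $xA$, the function $J(Df)$ does not take both signs on sets of positive measure in $xA$. Then $G$ has no inversion.*

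*Proof.* Let $f$ be an inversion and put $N_0=\exp\mathfrak n$. Take test functions $\psi$ on $G/N_0\setminus\{qN_0\}$ and $\varphi$ on $G/A\setminus\{pA\}$. Multiply them by invariant volume forms and pull back to $G$. This gives closed forms $\Omega$ and $\Theta$ of complementary degrees and weights.

Radial integration from $pA$ in $G/A\cong\mathbb R^l$ gives $\Theta=d\eta$ with $\eta=0$ near $p$. Also, $f$ maps a neighbourhood of $\infty$ into the complement of $\operatorname{supp}\Omega$. Let $\chi$ be a cutoff equal to $1$ on a large ball. For small $\rho$,
$$0=\int f_\rho^*\Omega\wedge d(\chi\eta)=\int f_\rho^*\Omega\wedge\chi\Theta .$$
In the limit, $\int\varphi\,(\psi\circ f)\,J(Df)=0$. Hence $(\psi\circ f)J(Df)$ has integral zero on almost every coset.

Taking countably many $\psi\ge0$ shows that $J(Df)=0$ almost everywhere. Apply this to $\gamma\circ f$, for $\gamma$ in a countable dense subset of $\Gamma$. At almost every $x$ we get $J(\gamma Df(x))=0$ for all $\gamma\in\Gamma$. This fails for $\gamma=Df(x)^{-1}$. ∎

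## 4. Constructing stiff spaces

In Sections 4–6 we assume that $\Gamma$ is irreducible on $\mathfrak g_1$. It is then a reductive algebraic group, possibly disconnected.

For $\mathbb K=\mathbb R$ or $\mathbb C$, let $\Gamma_{\mathbb K}$ be the graded automorphism group of $\mathfrak g\otimes\mathbb K$. Let $\Gamma^\circ$ be the identity component of $\Gamma_{\mathbb C}$. Fix a maximal $\mathbb K$-split torus $T$, with normalizer $N_T$. It contains the dilations. For any minimal $\mathbb K$-parabolic subgroups $B,B'\supset T$ we have the Bruhat decomposition $\Gamma_{\mathbb K}=B'N_TB$ [BT]. We complexify without changing notation.

Let $\mathcal P$ be the convex hull of the $T$-weights of $\mathfrak g_1$. To a face $F$ of $\mathcal P$ we attach the following objects.

- The subalgebra $\mathfrak f$ spanned by the weight spaces in the cone over $F$. We also call $\mathfrak f$ a *face*. It is generated by $\mathfrak f_1$.
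- A generic derivation $E_{\mathfrak f}\in\operatorname{Lie}T$ with nonnegative eigenvalues and kernel $\mathfrak f$.
- The retraction $\pi_{\mathfrak f}=\lim_{t\to\infty} e^{-tE_{\mathfrak f}}$. Pullback by it preserves every invariant space of forms.
- The centralizer $L_{\mathfrak f}$ of $E_{\mathfrak f}$ in $\Gamma^\circ$. Its $T$-roots are those parallel to $F$.

### Nested faces

Let $\mathfrak a\subsetneq\mathfrak b$ be nonzero faces. Let $\mathfrak n$ be the sum of the weight spaces of $\mathfrak b$ outside $\mathfrak a$; it is an ideal of $\mathfrak b$. Let $\omega$ span $\Lambda^{\rm top}\mathfrak n^*\subset\Lambda\mathfrak g^*$. This form is closed, because its kernel $\mathfrak a\oplus\ker\pi_{\mathfrak b}$ is a subalgebra.

**Lemma 4.1.** *Assume:*

(i) *some $\zeta\in\mathfrak b_{\mathbb C}^*$ is nonzero on every $L_{\mathfrak b}$-conjugate of $\mathfrak a$;*

(ii) *there is no $s\in N_T$ such that $s\mathfrak n\subset\mathfrak b$ and $s\mathfrak n\cap\mathfrak a$ is a line in $\mathfrak a_1$.*

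*Then $M=\operatorname{span}\Gamma_{\mathbb K}\omega$ is stiff.*

By counting dimensions, (i) holds whenever $\dim\mathfrak a$ exceeds the dimension of the orbit $L_{\mathfrak b}\mathfrak a$ in the Grassmannian.

*Proof.* Write $L=L_{\mathfrak b}$ and $\pi=\pi_{\mathfrak b}$.

*Step 1: reduction to $L$.* Some minimal parabolic $B\supset T$ fixes the line $\mathbb C\omega$, while its opposite $B^-$ preserves $\mathfrak b$ and $\mathfrak n$. In particular $M_1=\operatorname{span}\Gamma^\circ\omega$ is irreducible. Its extreme eigenspace $M_0=\pi^*M_1$ is the irreducible $L$-module generated by $\omega$.

The space $\mathcal T=\mathfrak b_1\wedge\Lambda^{\rm top}\mathfrak n$ is $B^-$-invariant. It consists of cycles, since $\mathbb CX+\mathfrak n$ is a nilpotent subalgebra for each $X\in\mathfrak b_1$.

Suppose $\sigma_\tau(\gamma\omega)\ne0$ for some $\tau\in\mathcal T$ and $\gamma\in B^-sB$. Then $\sigma_{\tau'}(s\omega)\ne0$ for some $\tau'\in\mathcal T$. So $s\mathfrak n\subset\mathfrak n+\mathfrak a_1$ and $\dim(s\mathfrak n\cap\mathfrak a_1)\le1$. By (ii), $s\mathfrak n=\mathfrak n$, and hence $\gamma M_1=M_1$.

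The $\mathbb K$-points of $\Gamma^\circ$ are Zariski dense. Therefore the $\sigma_\tau$ with $\tau\in L\mathcal T$ vanish on every $\gamma M_1\ne M_1$. They do not all vanish on $M_1$, so $M$ is the direct sum of the distinct $\gamma M_1$.

Let $u\in\mathcal D\otimes M$ be a solution, with component $u_1$ in $M_1$. Then $u_0=\pi^*u_1$ is killed by these $\sigma_\tau$. It suffices to prove $u_0=0$. Indeed, the values of all such $u_1$ then span a proper $\Gamma^\circ$-submodule of $M_1$, so they vanish, and by symmetry $u=0$.

*Step 2: equations from every layer.* Let $P\subset L$ be the parabolic subgroup on whose Lie algebra $\operatorname{ad}E_{\mathfrak a}\le0$. It preserves $\mathfrak a$, and its unipotent radical acts trivially there. So $\mathfrak a$ defines a completely reducible homogeneous bundle $\mathcal A=\bigoplus\mathcal A_j$ on $L/P$, inside the trivial bundle with fibre $\mathfrak b$.

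Let $\mathcal L\cong\det\mathcal A^*$ be dual to the line bundle with fibres $\mathbb C\,l\omega$, $l\in L$. We use the Borel–Weil–Bott theorem [B]: an irreducible homogeneous bundle has cohomology in at most one degree, and that cohomology is irreducible. Thus $H^0(\mathcal L)=M_0^*$. Put
$$\mathcal N_j=H^0(\mathcal A_j\otimes\mathcal L)\subset\mathfrak b_j\otimes M_0^*.$$

The $\sigma_\tau$ with $\tau\in L\mathcal T$ belong to $\mathcal N_1$. They generate every fibre, since the vectors $\sigma_\tau(\omega)$ with $\tau\in\mathcal T$ fill $\mathfrak a_1$. By complete reducibility they span $\mathcal N_1$. So $\mathcal N_1u_0=0$.

Suppose $\mathcal N_{j-1}u_0=0$, and take
$$\sum X\otimes Y\otimes\lambda\in H^0(\mathcal A_1\otimes\mathcal A_{j-1}\otimes\mathcal L).$$
Both $\sum XY\lambda(u_0)$ and $\sum YX\lambda(u_0)$ vanish, so $\sum[X,Y]\lambda(u_0)=0$. The bracket $\mathcal A_1\otimes\mathcal A_{j-1}\to\mathcal A_j$ is a split surjection. Hence $\mathcal N_ju_0=0$ for all $j$.

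*Step 3: the symbol.* By (i), $\zeta$ is a nowhere vanishing section of $\mathcal A^*$. So the Koszul complex $(\Lambda^\bullet\mathcal A^*,\zeta\wedge)$ is exact. Its terms are completely reducible and globally generated, so they have no higher cohomology. The complex of global sections is therefore exact. In top degree this says that
$$\zeta:H^0(\mathcal A\otimes\mathcal L)\to M_0^*$$
is onto.

Thus $u_0$ is killed by a square matrix with entries in $\mathfrak g$ whose determinant in the symmetric algebra $S(\mathfrak g)$ is nonzero. Clear denominators of $u_0$ on the right and take top Poincaré–Birkhoff–Witt symbols. This gives $u_0=0$. ∎

**Remark 4.2.** Call the pair $\mathfrak a\subset\mathfrak b$ *primitive* if $\mathfrak n$ lies in no proper face of $\mathfrak b$. If the pair is primitive, or if $\mathfrak b=\mathfrak g$, then $s\mathfrak n\subset\mathfrak b$ forces $s\mathfrak b=\mathfrak b$. In that case $s\mathfrak n\cap\mathfrak a$ is an ideal of $\mathfrak a$. So (ii) holds provided $\mathfrak a$ has *no abelian factor*, meaning that no nonzero vector of $\mathfrak a_1$ is central in $\mathfrak a$.

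If instead $\mathfrak n$ lies in a proper face $\mathfrak c$ of $\mathfrak b$, then $\mathfrak a_1$ has weight vectors outside $\mathfrak c$. Each of them commutes with $\mathfrak n$, because a sum of weights lies in a face only if both summands do.

### Cohomology classes

In the next two lemmas $\mathbb K=\mathbb C$. Both use the following observation.

(∗) *Let $\omega=\pi_{\mathfrak f}^*\omega\neq0$ be closed, homogeneous and of positive degree, and let $M=\operatorname{span}\Gamma_{\mathbb C}\omega$. If $\pi_{\mathfrak f}^*u=0$ for every solution $u\in\mathcal D\otimes M$, then $M$ is stiff.*

Indeed, the values of solutions span an invariant subspace $M'$ killed by $\pi_{\mathfrak f}^*$. An invariant complement of $M'$ then contains $\omega$, so $M'=0$.

**Lemma 4.3.** *Let $R$ be a $\Gamma_{\mathbb C}$-invariant subspace of $\ker(\Lambda^2\mathfrak g_1\to\mathfrak g_2)$, and let $\mathfrak f$ be a face. Suppose that for every 1-form $\alpha$ over $\mathcal D$ with $d\alpha|_R=0$ there is $g\in\mathcal D$ with $\alpha(X)=Xg$ for all $X\in\mathfrak f_1$. If the pullback of some nonzero class in $H^2(\mathfrak f)$ vanishes on $R$, then there is an invariant stiff space.*

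*Proof.* We may take the class homogeneous. Choose an invariant complement $\mathcal H$ to the coboundaries among the 2-cocycles of $\mathfrak g$. Represent the pulled-back class by $\omega=\pi_{\mathfrak f}^*\omega\in\mathcal H$, and let $M=\operatorname{span}\Gamma_{\mathbb C}\omega$.

A solution $u\in\mathcal D\otimes M$ is the leading part of some $d\alpha$, and $d\alpha|_R=0$. After subtracting $dg$, we may assume $\alpha|_{\mathfrak f_1}=0$. Suppose $\mathfrak f_j$ is the first layer of $\mathfrak f$ on which $\alpha$ is nonzero. The lowest-weight part of $d\alpha|_{\mathfrak f}$ is then the Lie algebra coboundary of $\alpha|_{\mathfrak f_j}$, which is nonzero since $j\geq2$. So in all cases $\pi_{\mathfrak f}^*u$ is a $\mathcal D$-combination of coboundaries. It also lies in $\mathcal D\otimes\mathcal H$, so it is zero. Apply (∗). ∎

**Lemma 4.4.** *Let $\mathfrak f$ be a face such that either $\mathfrak f=\mathfrak g$, or $L_{\mathfrak f}$ has semisimple rank $\dim F$. Let $S$ be the group of automorphisms of $\mathfrak f$ induced by $L_{\mathfrak f}$ and by the stabilizer of $F$ in $N_T$. There is an invariant stiff space in either of these cases:*

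(a) *$[S,S]$ fixes a nonzero class in $H^k(\mathfrak f)$ with $0<k<\dim\mathfrak f$;*

(b) *every semisimple element of $[S,S]$ fixes a plane in $\mathfrak f$ pointwise.*

*Proof.* To see that (b) implies (a), we average the weighted Euler characteristic used in [DS] over a maximal compact subgroup $K$ of $[S,S]$:
$$\sum_{k,w}(-1)^kt^w\dim H^{k,w}(\mathfrak f)^K=\int_K\prod_j\det(1-t^j\gamma|_{\mathfrak f_j^*})\,d\gamma .$$
Under (b), the right side vanishes to order at least two at $t=1$. The bottom and top degrees contribute $1\pm t^c$ for some $c>0$, which does not. So some other degree contributes.

Assume (a). Since $S$ is reductive, Poincaré duality gives $S$-semi-invariant cocycles $\omega,\omega'$ of positive degrees whose product is a volume form on $\mathfrak f$.

We claim that one of them spans a stiff line for $\mathfrak f$. Otherwise there are closed, hence exact, forms over the skew field of $\mathfrak f$ with leading parts $a\omega$ and $b\omega'$, where $a,b\ne0$. Multiply them using the invariant pairing $(a,b)\mapsto a^tb$. The product $a^tb\,\omega\wedge\omega'$ is an exact top-degree form with trivial coefficients, so it is zero. This is a contradiction.

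Say $\mathbb C\omega$ is stiff for $\mathfrak f$. Pull $\omega$ back by $\pi_{\mathfrak f}$, and let $M=\operatorname{span}\Gamma_{\mathbb C}\omega$. By (∗), it is enough to show $M|_{\mathfrak f}=\mathbb C\omega$. This is clear if $\mathfrak f=\mathfrak g$. Otherwise the weight of $\omega$ is fixed by the Weyl group of $L_{\mathfrak f}$, so up to sign it lies over the relative interior of $F$. For $s\in N_T$, it follows that $s\omega|_{\mathfrak f}=0$ unless $sF=F$. Now use $\Gamma_{\mathbb C}=B'N_TB$, with $B'$ preserving $\mathfrak f$ and $B$ preserving $\ker\pi_{\mathfrak f}$. ∎

## 5. Algebras without stiff spaces

The *Cartan algebra* is the free nilpotent Lie algebra of rank two and step three.

**Theorem 5.1.** *Take $\mathbb K=\mathbb C$. If $\dim\mathcal P\ge1$ and there is no $\Gamma_{\mathbb C}$-invariant stiff space, then $\mathfrak g$ is abelian, a Heisenberg algebra, or the Cartan algebra.*

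*Proof.* The isomorphism types of the irreducible $\Gamma^\circ$-summands of $\mathfrak g_1$ are permuted transitively by $\Gamma$ and complex conjugation. For the trace form, their highest weights therefore have the same length and the same pairing with the half-sum $\rho$ of positive roots. In particular, the vertices of $\mathcal P$ are exactly the extremal weights.

### Step 1. Vertices and edges

Every vertex weight space is a line. Otherwise Lemma 4.1 applies to that vertex inside an edge: the orbit has dimension at most one, and $s\mathfrak n\cap\mathfrak a_1$ is $0$ or $\mathfrak a_1$.

Let $\mathfrak e$ be an edge. If it is parallel to a root, then $\mathfrak e_1$ is an irreducible $SL_2$-module. Otherwise $\mathfrak e_1$ is the sum of the two vertex lines. Let $X$ be a vertex vector of $\mathfrak e$, and let $Y$ be the next weight vector along the edge. Call the edge *commuting* if $[X,Y]=0$.

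### Step 2. Some edge $\mathfrak e$ is not commuting

Then $\dim\mathfrak e\ge3$, and $\mathfrak e$ has no abelian factor. Let $r\ge2$ be minimal with $\operatorname{ad}_X^rY=0$. The cycle $X\wedge\operatorname{ad}_X^{r-1}Y$ is not a boundary, because $\Lambda^3\mathfrak e$ has no vector of its $T$-weight. So $H^2(\mathfrak e)$ contains a class of weight at least three.

**The case $\dim\mathfrak g_1=2$.** If $\mathfrak g_3=0$, then $\mathfrak g$ is Heisenberg. Otherwise irreducibility gives $\dim\mathfrak g_3=2$. The torus $T\cap SL_2$ fixes both $[X,Y]$ and $Z=[X,[Y,[X,Y]]]$. So $Z=0$ by Lemma 4.4(b). If $\Gamma^\circ=T$, this minimal relation gives a class in $H^2$ that contradicts Lemma 4.4(a). Hence $\Gamma^\circ=GL_2$. The fourth layer of the free Lie algebra is $GL_2$-irreducible, so $\mathfrak g_4=0$. Thus $\mathfrak g$ is the Cartan algebra.

We now assume $\dim\mathfrak g_1\ge3$ and derive a contradiction. If $\dim\mathcal P=1$, put $\mathfrak f=\mathfrak g$; then $L_{\mathfrak f}$ has type $A_1$. Otherwise let $\mathfrak f$ be a two-dimensional face containing $\mathfrak e$.

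**In the latter case, the pair $\mathfrak e\subset\mathfrak f$ is primitive.** Suppose not, so that the complementary ideal $\mathfrak n$ lies in a proper face.

If a vertex vector $X'\in\mathfrak n$ commutes with $\mathfrak e_1$, apply Lemma 4.3 to the face $\mathfrak e$, with $R$ the space of all quadratic relations and $g=X'^{-1}\alpha(X')$. This produces a stiff space.

Otherwise, by Remark 4.2, $F$ is a triangle. Its vertex vectors can be labelled $X,Y'\in\mathfrak e$ and $X'$ so that $[X,X']=0$ and $[Y',X']\ne0$. No reflection of $F$ in $N_T$ can exchange $X$ and $Y'$. So $\mathfrak e$ is not parallel to a root, and $[X,Y']\ne0$.

Thus $X,X'$ is the only commuting pair of vertices. The edge $\mathfrak a$ joining them is preserved by the stabilizer of $F$ in $N_T$, and hence also by $L_{\mathfrak f}$. Its complementary ideal contains $[X,Y']$ and $[X',Y']$, so $\mathfrak a\subset\mathfrak f$ is primitive. Lemma 4.1 applies to this pair, a contradiction.

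Lemma 4.1 and Remark 4.2 now give $3\le\dim\mathfrak e\le\dim L_{\mathfrak f}\mathfrak e$ when $\dim F=2$. So only the following cases remain. Write $L'=[L_{\mathfrak f},L_{\mathfrak f}]$.

**Types $A_1$, $B_2$, $G_2$.** These have no outer automorphisms, and $\mathfrak f_1$ is multiplicity free. So $[S,S]$ is the image of $L'$. Every irreducible $L'$-module either has a zero weight or is symplectic. By Lemma 4.4(a), the bracket is injective on invariant bivectors in $\Lambda^2\mathfrak f_1$. Hence each summand of $\mathfrak f_1$ contributes an independent zero weight vector, lying either in $\mathfrak f_1$ or in a trivial summand of $\mathfrak f_2$.

By Lemma 4.4(b) there is only one summand, and so $\mathfrak e$ is parallel to a root $\alpha$. Let $\mu$ be the weight of $X$. Then $[X,Y]$ is a highest weight vector whose $L'$-weight $2\mu-\alpha$ is nonzero and lies in the root lattice. The module it generates supplies a second zero weight vector. This contradicts Lemma 4.4(b).

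**Type $A_2$, with $\mathfrak e$ not parallel to a root.** Choose positive roots adapted to $\mathfrak e\subset\mathfrak f$, so that $X$ and $Y$ are both highest weight vectors. The highest weights in $F$ lie on a circle and on a line orthogonal to $\rho$. So there are exactly two of them, and they are exchanged by the symmetry of the $A_2$ diagram. Thus $\mathfrak f_1=V\oplus V^*$ as an $L'$-module, with $V\not\cong V^*$.

Elements of $S$ preserving both summands lie in $L'$ times the scalars on each summand. It follows that $[S,S]\subset L'\cdot\{(t,t^{-1})\}$. The vector $[X,Y]$ generates a module of highest weight $(c,c)$ with $c\ge1$, on which $[S,S]$ acts through $L'$. Its zero weight space has dimension $c+1\ge2$. This contradicts Lemma 4.4(b).

### Step 3. All edges are commuting

Let $R$ be the $\Gamma^\circ$-span of all the bivectors $X\wedge Y$ from Step 1. It is $\Gamma_{\mathbb C}$-invariant. We verify the hypothesis of Lemma 4.3 with $\mathfrak f=\mathfrak g$.

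Let $d\alpha|_R=0$. On an edge not parallel to a root, $X\alpha(Y)=Y\alpha(X)$ gives $X^{-1}\alpha(X)=Y^{-1}\alpha(Y)$. On an edge with lowering operator $y$, put $X(t)=e^{ty}X$. Then $X(t)\wedge\dot X(t)\in R$, and so in $\mathcal D[[t]]$
$$\frac d{dt}\big(X^{-1}\alpha(X)\big)=X^{-2}\big(X\alpha(\dot X)-\dot X\alpha(X)\big)=0 .$$
The vectors $X(t)$ span $\mathfrak e_1$, and the edge graph is connected. So one $g\in\mathcal D$ satisfies $\alpha(X)=Xg$ for all vertex vectors $X$.

Likewise, for each $\gamma\in\Gamma^\circ$, one element $g_\gamma$ works for all the vectors $\gamma X$. Each Borel subgroup containing $T$ fixes a vertex line, so $g_{\gamma b}=g_\gamma$ for $b$ in such a subgroup. These subgroups generate $\Gamma^\circ$. Hence $\alpha(X)=Xg$ on all of $\mathfrak g_1$.

By Lemma 4.3, $H_2(\mathfrak g)=R$. That is, $\mathfrak g$ is the free Lie algebra on $\mathfrak g_1$ modulo $R$.

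**Several summands.** Scaling the irreducible summands of $\mathfrak g_1$ independently preserves $R$, so these scalings lie in $T$. Each summand therefore generates a $\Gamma^\circ$-invariant face. By Lemma 4.1 with $\mathfrak b=\mathfrak g$, each summand is a line. Then $\mathcal P$ is a simplex with commuting edges, and $\mathfrak g$ is abelian.

**One summand.** Let $X$ have highest weight $\mu$, put $\mu_i=\langle\mu,\alpha_i^\vee\rangle$, and let $y_i$ be the simple lowering operators. Then $R$ is generated by the $X\wedge y_iX$.

Add a node $0$ to the Dynkin diagram of $\Gamma^\circ$. Set $\langle\alpha_0,\alpha_i^\vee\rangle=-\mu_i$, and $\langle\alpha_i,\alpha_0^\vee\rangle=-1$ whenever $\mu_i>0$. The new diagram is connected. Grade its Kac–Moody algebra by $\alpha_0$. The negative part is generated by a copy of $\mathfrak g_1$ and satisfies $R$, so it is a quotient of $\mathfrak g$. The Kac–Moody algebra is therefore finite-dimensional and simple [K, Ch. 4].

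Conversely, $X$ and the $y_i$ satisfy the Serre relations. So $\mathfrak g$ is the nilradical of the maximal parabolic subalgebra at node $0$, and $\Gamma^\circ$ is its Levi factor. The root $\alpha_0$ is at least as long as its neighbours. We finish by applying Lemma 4.1 with $\mathfrak b=\mathfrak g$.

Suppose $0$ is not an end node. One branch at $0$ is then a chain $A_{k-1}$, $k\geq2$, attached at its end by a simple bond. So $\mathfrak g_1=\mathbb C^k\otimes W$ with $\dim W\ge2$. The face generated by $\mathbb C^{k-1}\otimes W$ has orbit $\mathbb P^{k-1}$, so (i) holds. The dimension of $s\mathfrak n\cap\mathfrak a_1$ is $0$, $\dim W$, or $(k-1)\dim W/k$; the last value occurs when $s$ moves the factor $\mathbb C^k$. So (ii) holds unless $k=\dim W=2$. In that case the diagram is $A_3$ and $\mathfrak g$ is abelian.

For the permitted end nodes, $\mathfrak g$ is abelian or Heisenberg, with four exceptions. We list them in Bourbaki numbering, each with a face that has no abelian factor.

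| $\mathfrak g$ | face $\mathfrak a$ | $\dim\mathfrak a$ | $\dim\Gamma^\circ\mathfrak a$ |
|---|---|---|---|
| $(E_7,\alpha_2)$ | $(E_6,\alpha_2)$ | 21 | 6 |
| $(E_8,\alpha_2)$ | $(E_7,\alpha_2)$ | 42 | 7 |
| $(E_8,\alpha_1)$ | $(E_7,\alpha_1)$ | 33 | 12 |
| $(F_4,\alpha_4)$ | $(C_3,\alpha_1)$ | 5 | 5 |

Condition (ii) holds by Remark 4.2. Condition (i) holds by dimension in the first three rows. In the last row, $\mathfrak g_1$ is the spin module of $\mathrm{Spin}_7$ and $\mathfrak a_1$ is maximal isotropic in it. So any non-isotropic $\zeta\in\mathfrak g_1^*$ satisfies (i). All four exceptions thus have stiff spaces. ∎

## 6. Nonabelian real vertices

Now take $\mathbb K=\mathbb R$ and assume $\dim\mathcal P\ge1$. Let $\mathfrak a$ be the face at a vertex $\mu$, and write $\pi=\pi_{\mathfrak a}$. The stabilizer of $\mu$ in $N_T$ acts on $\mathfrak a$ as the product of the dilations and a compact group $K$. The Bruhat decomposition shows:
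$$\text{for }\gamma\in\Gamma,\text{ the map }\pi\gamma|_{\mathfrak a}\text{ is zero or a dilation times an element of }K.\tag{6.1}$$
Since $\Gamma$ is irreducible on $\mathfrak g_1$, it follows that $K$ is irreducible on $\mathfrak a_1$. Also, $BN_T\mathfrak a_1$ spans $\mathfrak g_1$ for every minimal parabolic $B\supset T$. In particular $N_T$ is transitive on the vertices.

**Proposition 6.1.** *If $\mathfrak a$ is nonabelian, then $G$ has no inversion.*

*Proof.* Suppose $G$ has an inversion. By irreducibility, $\mathfrak a$ has no abelian factor.

### Step 1. $\mathfrak a$ is of one of five types

We claim that $\mathfrak a$ is a Heisenberg algebra $\mathfrak h_n$, a complexified Heisenberg algebra, a quaternionic or octonionic Heisenberg algebra, or the free step two algebra of rank three. If $\dim\mathfrak a\le4$, irreducibility gives $\mathfrak a=\mathfrak h_1$. So assume $\dim\mathfrak a\ge5$.

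Let $\mathfrak b$ be an edge at $\mu$, and let $\mathfrak a'\cong\mathfrak a$ be its other vertex. The pair $\mathfrak a'\subset\mathfrak b$ satisfies (ii), because $\mathfrak a_1'$ is a single weight space of dimension at least two. Its form $\omega$ is divisible by every real covector in $\mathfrak a_1^*$. Lemma 4.1 and Proposition 3.1 therefore force
$$\dim\mathfrak a\le\delta:=\dim L_{\mathfrak b}\mathfrak a'.$$

So there are restricted roots parallel to the edge. They generate a simple algebra $\mathfrak l=\mathfrak u^-\oplus\mathfrak l_0\oplus\mathfrak u^+$ of real rank one. Here $\delta=\dim\mathfrak u^+\ge5$, and $\mathfrak b_1$ is generated from $\mathfrak a_1$ by $\mathfrak u^-$.

The table lists the possibilities for $\mathfrak l$ in standard coordinates. The element $H$ spans the split torus of $\mathfrak l$, and $\mathfrak k=[\mathfrak l_0,\mathfrak l_0]$ is compact. The last column defines an element $\chi\in\mathbb RH+\mathfrak k_{\mathbb C}$.

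| $\mathfrak l$ | $\delta$ | $\mathfrak k$ | $H$ | $\chi$ |
|---|---|---|---|---|
| $\mathfrak{so}(m+1,1)$, $m\ge5$ | $m$ | $\mathfrak{so}(m)$ | $\epsilon_1$ | $\epsilon_1+\epsilon_2$ |
| $\mathfrak{su}(m+1,1)$, $m\ge2$ | $2m+1$ | $\mathfrak{su}(m)$ | $\epsilon_1-\epsilon_{m+2}$ | $\epsilon_1+\epsilon_2-\epsilon_{m+1}-\epsilon_{m+2}$ |
| $\mathfrak{sp}(2,1)$ | $7$ | $\mathfrak{sp}(1)^2$ | $\epsilon_1+\epsilon_2$ | $2\epsilon_1+\epsilon_2+\epsilon_3$ |
| $\mathfrak{sp}(m+1,1)$, $m\ge2$ | $4m+3$ | $\mathfrak{sp}(m)$ | $\epsilon_1+\epsilon_2$ | $\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_4$ |
| $\mathfrak f_{4(-20)}$ | $15$ | $\mathfrak{so}(7)$ | $2\epsilon_1$ | $3\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_4$ |

The roots of $\mathfrak u^+$ are nonnegative on $\chi$. The numbers of them that vanish on $\chi$ are $1,2,1,4,1$ respectively. In each row $h=2H-\chi$ is the sum of the coroots of one or two strongly orthogonal vanishing roots. So $h$ belongs to an $\mathfrak{sl}_2$-triple $(e_+,h,e_-)$ that commutes with $\chi$.

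**The algebra $\mathfrak k$ acts nontrivially on $\mathfrak a_1$.** Suppose it acts trivially. Then the top eigenspace of $\chi$ in $\mathfrak b_1$ contains $\mathfrak a_1$ and generates a complex face $\mathfrak b'$. In $\mathfrak b_1'$, the top eigenspace of $h$ is $\mathfrak a_1$, with some eigenvalue $c>0$. The bottom eigenspace generates a face $\mathfrak a''\cong\mathfrak a_{\mathbb C}$, whose $L_{\mathfrak b'}$-orbit has dimension at most four. So $\mathfrak a''\subset\mathfrak b'$ satisfies (i).

For $X,Y\in\mathfrak a_1''$ we have $e_-[X,e_+Y]=c[X,Y]$. So no nonzero $X\in\mathfrak a''_1$ commutes with the complementary ideal. By Remark 4.2, the pair is primitive and satisfies (ii). Its form $\omega$ is again divisible by the real covectors in $\mathfrak a_1^*$. Lemma 4.1 over $\mathbb C$ and Proposition 3.1 give a contradiction.

**Identification of $\mathfrak a$.** In the third row, replace $\mathfrak k$ by a factor $\mathfrak{sp}(1)$ that acts nontrivially, and put $m=1$. If $\mathfrak a$ is not Heisenberg, then $\dim\mathfrak a_1\le\delta-2$. The nontrivial irreducible real $\mathfrak k$-modules $W$ of dimension at most $\delta-2$ are as follows.

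- For $\mathfrak{so}(m)$ in the first row: none.
- For $\mathfrak{su}(m)$: $\mathbb R^3$ if $m=2$, and $\mathbb R^6$ if $m=4$.
- For $\mathfrak{sp}(m)$: $\mathbb H^m$; also $\mathbb R^3$ and $\mathbb R^5$ if $m=1$, and $\mathbb R^5$ if $m=2$.
- For $\mathfrak{so}(7)$ in the last row: $\mathbb R^7$ and $\mathbb R^8$.

The image of $\mathfrak k$ is an ideal of $\operatorname{Lie}K$. By Clifford's theorem, $\dim\mathfrak a_1$ is a multiple of $\dim W$ for any $W$ that occurs in it. Since $2\dim W>\delta-2$ in every case, $\mathfrak a_1=W$.

Now $\mathfrak a_2$ is a nonzero quotient of $\Lambda^2W$ of dimension at most $\delta-\dim W$. This leaves three cases:

- $W=\mathbb R^3$ for $\mathfrak{sp}(1)$, with $\mathfrak a_2=\Lambda^2W$;
- $W=\mathbb R^8$, with $\mathfrak a_2=\mathbb R^7$;
- $W=\mathbb H^m$, with $\mathfrak a_2^*$ spanned by two or three Kähler forms of a quaternionic structure.

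In each case the dimension bound leaves no room for a third layer. This proves the claim.

### Step 2. The five types

We verify the hypothesis of Proposition 3.4 for $\mathfrak g=\mathfrak a\oplus\ker\pi$. Let $f$ be any inversion and put $\Phi=\pi Df|_{\mathfrak a}$, so that $J(Df)=\det\Phi$.

If $\mathfrak a$ is $\mathfrak h_1$, every graded automorphism preserves orientation. The same holds in the quaternionic and octonionic cases, where the graded automorphism groups are $\mathbb R_+\times Sp(m)Sp(1)$ and $\mathbb R_+\times \mathrm{Spin}(7)$ [P1]. By (6.1), $\det\Phi\ge0$.

In the other cases we choose a closed left-invariant form $\kappa$ on $A$ and consider
$$v=(f_P^*\pi^*\kappa)|_{\mathfrak a}=\Phi^*\kappa .$$
By (2.1), $v$ lies in $L^r$ on almost every coset $xA$, for some $1<r<\infty$. Let $\beta$ be a closed left-invariant form on $A$ such that $\kappa\wedge\beta$ has degree and weight one less than the volume form. Lemma 2.1(c), applied to the cycle dual to $\beta$, gives
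$$\sum_iX_i(\xi^i\wedge v\wedge\beta)=0\tag{6.2}$$
along almost every coset. The sum runs over a basis of $\mathfrak a_1$.

*Free step two algebra of rank three.* Take an orthonormal basis $\xi_1,\xi_2,\xi_3$ of $\mathfrak a_1^*$, and $\theta_i\in\mathfrak a_2^*$ with $d\theta_1=\xi_2\wedge\xi_3$ and cyclically. The form $\kappa=\sum_{\rm cyc}\xi_1\wedge\theta_2\wedge\theta_3$ is closed and is $O(3)$-invariant up to sign. So $v=a\kappa$ for a function $a$. Taking $\beta=\xi_3\wedge\theta_2$ in (6.2) gives $X_1a=0$, and likewise $X_2a=X_3a=0$. Thus $a$ is constant and in $L^r$ on almost every coset. Hence $a=0$ and $\Phi=0$.

*The algebra $\mathfrak h_n$ with $n\ge2$, and complexified Heisenberg algebras.* Here $K$ preserves a complex structure on $\mathfrak a_1$ up to sign. Its complex linear elements preserve the orientation of $\mathfrak a$. So its antilinear elements all have determinants of the same sign.

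For $\mathfrak h_n$, take $\kappa=\theta\wedge dz_1\wedge\dots\wedge dz_n$, where $\theta$ is the contact form. In the complexified case, let $\kappa$ be the holomorphic volume form. Then $v=a\kappa+b\bar\kappa$. By (6.1), $a\ne0$ exactly where $\Phi$ is nonzero and linear, and $b\ne0$ exactly where $\Phi$ is nonzero and antilinear.

For $\bar Z\in\mathfrak a_1^{0,1}$, take $\beta=\iota_{\bar Z}(d\bar z_1\wedge\dots\wedge d\bar z_n)$ in the first case and $\beta=\iota_{\bar Z}\bar\kappa$ in the second. In both cases $\bar\kappa\wedge\beta=0$, so (6.2) gives $\bar Za=0$. Likewise $\bar Z\bar b=0$. Thus $a$ and $\bar b$ are CR functions, respectively holomorphic functions, on almost every coset.

Such a function either vanishes identically or is nonzero almost everywhere. For CR functions on the Heisenberg group this is the classical boundary uniqueness theorem; see [BH]. Since $ab=0$, one of $a,b$ vanishes identically on the coset. So $\det\Phi$ does not change sign there.

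In every case Proposition 3.4 gives a contradiction. ∎

## 7. Proofs of the theorems

*Proof of Theorem 1.* The implication (1)⇒(2) is in [CDKR]; see also [F]. A metric inversion distorts cross-ratios by a bounded factor, so (2)⇒(3).

Assume (3), and suppose $G$ is not an Iwasawa group. By Corollary 3.2, $\Gamma$ is irreducible on $\mathfrak g_1$. Let $\mathcal P$ be the real weight polytope.

Suppose first that $\mathcal P$ is a point. Then $\Gamma$ is compact modulo dilations, so it acts by similarities of some inner product on $\mathfrak g_1$. For the corresponding metric, an inversion $f$ is 1-quasiconformal [CCLO], hence smooth and conformal [CC]. By [CO, Theorem 4.1], a conformal map on a connected open subset of a non-Iwasawa Carnot group is affine. This contradicts $f(p)=\infty$.

So $\dim\mathcal P\ge1$. By Proposition 6.1, the vertex faces are abelian. By Proposition 3.3, there is no $\Gamma$-invariant stiff space. By Theorem 5.1, $\mathfrak g$ is the Cartan algebra.

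Let $X,Y$ generate $\mathfrak g$, and put $W=[X,Y]$. Consider the complementary subalgebras
$$\mathfrak a=\langle X,[X,W]\rangle,\qquad \mathfrak n=\langle Y,W,[Y,W]\rangle .$$
If $\gamma X=aX+cY$ and $\Delta=\det(\gamma|_{\mathfrak g_1})$, then $J(\gamma)=a^2\Delta$ and $\det\gamma=\Delta^5$. The Jacobian of an inversion has constant sign, so $J(Df)$ does not change sign. Proposition 3.4 gives the final contradiction. ∎

*Proof of Theorem 2.* If $H$ is not of Carnot type, this is the main theorem of [CP]. Otherwise $H=G\rtimes\mathbb R$, where $\mathbb R$ acts by the dilations of a Carnot group $G$. This $G$ is not an Iwasawa group, since $H$ is not symmetric. A self-quasi-isometry of $H$ induces a quasi-Möbius homeomorphism of $\partial H=\hat G$. By Theorem 1, it fixes $\infty$. ∎
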